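# The Hartle–Hawking–Israel state: necessary and sufficient conditions for existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which spacetimes with a bifurcate Killing horizon carry a Killing-invariant Hadamard state of the Klein–Gordon field, when the bifurcation surface is compact and separating. Such a state exists if and only if the Killing field is timelike in both wedges, the wedges are exchanged by an isometric reflection, and, for zero mass, they are non-parabolic. We then classify all invariant Hadamard two-point functions on the whole spacetime. No analyticity, field equation for the metric, or asymptotic condition is assumed. We also prove the Kay–Lupo conjecture on the Kruskal black hole in a box.

## 1. Introduction

### 1.1 Setting

Let $(M,g)$ be a connected, smooth, globally hyperbolic spacetime of dimension $n\ge3$. Let $K$ be a complete Killing field with flow $\Phi_t$. Let $B$ be a compact connected component of the zero set of $K$, of codimension two. We assume that $B$ lies in a smooth spacelike Cauchy surface $\Sigma$ and separates it into two parts $\Sigma^\pm$.

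The *wedges* $M^\pm$ are the domains of dependence of $\Sigma^\pm$. We write $\kappa>0$ for the surface gravity and put $\beta=2\pi/\kappa$. The Klein–Gordon operator is $P=-\Box_g+m$, with a constant $m\ge0$.

A *wedge reflection* is an isometry $R$ of $M^+$ onto $M^-$ that commutes with the flow and near $B$ equals $\exp X\mapsto\exp(-X)$, for $X$ normal to $B$.

On a spacelike hypersurface with future unit normal $\nu$, write $K=N\nu+b$ with $b$ tangent. Where $N\ne0$, put
$$Q(\xi)=|\xi|^2-N^{-2}|b\cdot\xi|^2 .$$
If $K$ is timelike on $M^\pm$, we call $M^\pm$ *non-parabolic* if, for some nonempty open $O\subset\Sigma^\pm$,
$$\int_O|f|^2\le C\int_{\Sigma^\pm}|N|\big(Q(df)+m|f|^2\big),\qquad f\in C_c^\infty(\Sigma^\pm).\tag{1.1}$$
This always holds if $m>0$.

### 1.2 Previous results

Hartle and Hawking [HH] and Israel [I] proposed that a black hole has an invariant equilibrium state which is regular across the horizon. The best results known to me are the following.

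* Kay and Wald [KW], and Kay [K2], proved uniqueness of invariant Hadamard states on a subalgebra attached to the horizon (see also [KL, App. B]). Assuming a wedge reflection, they proved the KMS property on a smaller subalgebra.
* Kay and Wald proved non-existence on Schwarzschild–de Sitter, and on Kerr under a superradiance hypothesis.
* Sanders [S] proved existence when the wedges are static and a wedge reflection exists. Gérard [G1] gave a short proof. In [G2] he treated massive fields on stationary wedges, assuming a wedge reflection and conditions at infinity.
* Pinamonti, Sanders and Verch [PSV] showed that a state which is assumed to be KMS cannot be Hadamard where $K$ is spacelike.
* Kay and Lupo [KL] conjectured non-existence on Kruskal spacetime with a reflecting wall in one wedge. They proved an analogue for the massless field in two-dimensional Minkowski space.

### 1.3 New results

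**Theorem A.** *A Hadamard state for $P$ on $M$ invariant under $\Phi_t$ exists if and only if:*

1. *$K$ is timelike everywhere on $M^+\cup M^-$;*
2. *a wedge reflection exists;*
3. *the wedges are non-parabolic.*

**Theorem B.** *Suppose these conditions hold. Then there is exactly one invariant Hadamard two-point function $\Lambda_{\rm HHI}$ on $M$ without zero modes, that is, without nonzero invariant one-particle vectors. Its quasi-free state is pure, and is $\beta$-KMS on the whole algebra of $M^+$. The invariant Hadamard two-point functions are exactly the sums $\Lambda_{\rm HHI}+W$, where $W$ is a smooth, real, symmetric bisolution of positive type that is annihilated by $K$ in each variable.*

**Theorem C (Kay–Lupo conjecture).** *Remove the region $r\ge r_w$ from the right wedge of Kruskal spacetime, where $r_w$ exceeds the horizon radius, and impose Dirichlet conditions at $r=r_w$. For no $m\ge0$ is there an invariant two-point function that is Hadamard in a neighbourhood of the bifurcation sphere.*

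Thus the wedge reflection, a hypothesis in [S, G1, G2], is forced by the existence of the state. An arbitrarily small static deformation of one exterior of Kruskal spacetime destroys all invariant Hadamard states, unless the exteriors remain isometric.

The necessity of condition 1 holds, with the same proof, for every smooth real $K$-invariant potential $m$. It excludes invariant Hadamard states on all rotating subextremal Kerr, Kerr–Newman and Kerr–de Sitter black holes, for any mass and with no superradiance hypothesis.

### 1.4 Method

An invariant Hadamard state restricts to the vacuum on each of the two horizons. This forces the scattering from past horizon to future horizon to be the same in the two wedges. That the two restrictions can conflict is the idea behind the conjecture of [KL].

We then solve an inverse problem: this scattering determines the wedge. The argument adapts the boundary control method of Belishev and Kurylev [BK]; compare Eskin [E] and Sá Barreto [SB].

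For existence we write Kay's double KMS state [K1] in a form that makes sense across $B$, with no Wick rotation. Deducing the Hadamard property from horizon data follows the strategy of [DMP].

## 2. Preliminaries

Statements about $M^+$ have counterparts for $M^-$, obtained by reversing the time orientation. We use them without comment. Inner products are antilinear in the first slot.

### 2.1 Solutions and states

Let $E=E_{\rm adv}-E_{\rm ret}$. Let $\mathcal S=EL^2_c(M)$ be the space of solutions with compactly supported Cauchy data in $H^1\times L^2$, with the corresponding topology. Put
$$\mathcal S^\pm=\{w\in\mathcal S: w=0\text{ on }M^\mp\},\qquad \mathcal S_c^\pm=EC_c^\infty(M^\pm).$$
Then $\mathcal S_c^\pm$ is dense in $\mathcal S^\pm$. Set
$$\sigma(w,w')=\int_\Sigma\bar w\,\partial_\nu w'-\partial_\nu\bar w\,w',\qquad q=i\sigma,\qquad H=iK.$$
We have $\sigma(Eu,w)=\int_M\bar uw$ and $\sigma(\mathcal S^+,\mathcal S^-)=0$. The energy is $\mathcal E(w)=q(Hw,w)$. For data supported where $N\neq0$ it equals
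$$\mathcal E(w)=\int N^{-1}|Kw|^2+N\big(Q(dw)+m|w|^2\big).\tag{2.1}$$

A two-point function is a distributional bisolution $\Lambda$ of positive type with $\Lambda(u,u')-\Lambda(u',u)=i\int uEu'$. Each one defines a quasi-free state, so it suffices to study two-point functions. We can write $\Lambda(\bar u,u')=\langle\psi Eu,\psi Eu'\rangle$, where $\psi$ is a linear map with dense range in a Hilbert space $\mathfrak h$, and
$$\langle\psi w,\psi w'\rangle-\langle\psi\bar w',\psi\bar w\rangle=q(w,w').\tag{2.2}$$

Let $\mathcal N^+$ be the set of null covectors that are positive on future timelike vectors, and let $\mathcal N^-=-\mathcal N^+$. By [R, SVW], $\Lambda$ is Hadamard if and only if the $\mathfrak h$-valued distribution $\psi E$ satisfies $\mathrm{WF}(\psi E)\subset\mathcal N^+$.

The Cauchy surface covariances of a Hadamard state are pseudodifferential, with the principal symbol of the vacuum [GW, G1, G3]. Explicitly, for smooth data $(f_0,f_1)=(w,\partial_\nu w)$ supported in a fixed compact set,
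$$\|\psi w\|^2=\tfrac12\big\||D|^{1/2}f_0+i|D|^{-1/2}f_1\big\|_{L^2}^2+O\big(\|f_0\|_{L^2}^2+\|f_1\|^2_{H^{-1}}\big).\tag{2.3}$$
Here $|D|^{\pm1/2}$ are properly supported operators with principal symbols $|\xi|^{\pm1/2}$.

**Lemma 2.1.** *If $\Lambda$ is Hadamard, $\psi$ extends continuously to $\mathcal S$.*

*Proof.* For $u$ supported in a fixed compact set, write $u=\Gamma_1u+\Gamma_2u$. Here the $\Gamma_j$ are properly supported operators of order zero, whose microsupports avoid $\mathcal N^-$ and $\mathcal N^+$ respectively. Then $\psi E\Gamma_1u$ and $\psi E\overline{\Gamma_2u}$ are $O(\|u\|_{L^2})$. By (2.2) and the energy estimate, so is $\psi E\Gamma_2u$. Finally, $w=E[P,\chi]w$ for a suitable temporal cutoff $\chi$. ∎

### 2.2 Coordinates near $B$

The null geodesics normal to $B$ form two horizons $\mathcal H_1,\mathcal H_2\simeq\mathbb R\times B$. Let $V$ and $U$ be future-increasing affine parameters on them, vanishing on $B$. Extend $V$ off $\mathcal H_1$, and $U$ off $\mathcal H_2$, as solutions of the eikonal equation. Extend the projection $\omega:\mathcal H_1\to B$ to be constant along $\nabla V$.

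Then $(U,V,\omega)$ are coordinates near $B$, with $\mathcal H_1=\{U=0\}$ and $\mathcal H_2=\{V=0\}$. After choosing the labels and the sign of $K$,
$$K=\kappa(V\partial_V-U\partial_U),\qquad M^+=\{U<0<V\},\qquad M^-=\{V<0<U\}$$
near $B$. Put $\rho(U,V,\omega)=(-U,-V,\omega)$. An isometry $M^+\to M^-$ commuting with the flow is a wedge reflection exactly when it equals $\rho$ near $B$.

A *box* is the set $\{|U|,|V|<\delta\}$ or one of its images under the flow, with the transported coordinates. For small $\delta$, boxes are causally convex and $K$ is timelike in their intersections with the wedges. In a box, $U$ and $V$ are nondecreasing along future causal curves. Every compact subset of $\mathcal H_j$ lies in a box.

Write $\mathcal H_j^\pm$ for the open half of $\mathcal H_j$ that borders $M^\pm$. Let $O^\pm$ be the component of $\{g(K,K)<0\}\cap M^\pm$ that meets the boxes.

We use geometric optics in its standard form. If $s$ solves the eikonal equation, there are functions $W=e^{i\lambda s}\sum_{j\le k}\lambda^{-j}A_j$ with $PW=O(\lambda^{-k})$. The $A_j$ can be prescribed on a hypersurface transverse to $\nabla s$, and
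$$2\nabla s\cdot\nabla A_0+(\Box s)A_0=0.\tag{2.4}$$

### 2.3 Horizon solutions

We write the formulas for $\mathcal H_1$. Those for $\mathcal H_2$ follow by exchanging $U$ and $V$.

For $F\in C_c^\infty(\mathcal H_1)$, choose a smooth extension $\tilde F$ compactly supported in a box, and put
$$w_F=E(1_{U>0}P\tilde F)=-E(1_{U<0}P\tilde F)\in\mathcal S.$$
Green's formula gives
$$\sigma(w,w_F)=2\int_{\mathcal H_1}\bar w\,\partial_VF\,dV\,d\omega,\qquad w\in\mathcal S.\tag{2.5}$$
So $w_F$ does not depend on the extension, and $w_F\in\mathcal S^\pm$ if $\operatorname{supp}F\subset\mathcal H_1^\pm$. In the box, the support properties of the propagators give
$$w_F=\tilde F-E_{\rm adv}(1_{U<0}P\tilde F)\ \text{ on }U<0,\qquad w_F=\tilde F-E_{\rm ret}(1_{U>0}P\tilde F)\ \text{ on }U>0.\tag{2.6}$$
Each subtracted term lies in $H^1_{\rm loc}$ and vanishes on the other side of $\mathcal H_1$. Hence $w_F|_{\mathcal H_1}=F$, and $q(w_F,w_G)=q(F,G):=2i\int\bar F\partial_VG$.

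Put $\hat F(p)=\int e^{ipV}F\,dV$. Write $F=F_++F_-$ with $\hat F_\pm$ supported in $\pm p\ge0$, and set
$$\|F\|_+^2=q(F_+,F_+)=\frac1\pi\int_0^\infty p\,\|\hat F(p)\|^2_{L^2(B)}\,dp.$$

**Lemma 2.2.** *Let $\Psi$ be a continuous linear map from $\mathcal S$ to a Hilbert space. If $\|\Psi w_F\|\le\|F\|_+$ on both horizons, then $\mathrm{WF}(\Psi E)\subset\mathcal N^+$ over $B$. If $\Psi w_F=0$ on both horizons, then $\Psi E$ is smooth near $B$.*

*Proof.* A null geodesic through $B$ is transverse to one of the horizons, say $\mathcal H_1$. Take a point $(x,\xi)\in\mathcal N^+$ on it, in a box, with $U(x)>0$. Let $\Gamma$ be a pseudodifferential operator supported near $x$, elliptic at $(x,\xi)$, and with small microsupport.

Put $z=E_{\rm adv}\Gamma f$. For every distribution $f$, $\mathrm{WF}(z)$ lies in the microsupport of $\Gamma$ together with its backward null flow-out. Choose $\chi$ compactly supported in the box, equal to $1$ near the support of $\Gamma$ and near the part of this flow-out in $U\ge0$. Let $F=\chi z|_{\mathcal H_1}$.

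Then $1_{U>0}[P,\chi]z\in L^2$. Also $\mathrm{WF}(F)\subset\{\xi(\partial_V)>0\}$, so $\|F\|_+<\infty$. By the closed graph theorem, both norms are $O(\|f\|_{H^{-k}})$ for every $k$. For smooth $f$,
$$E\Gamma f=w_F-E(1_{U>0}[P,\chi]z).\tag{2.7}$$
Hence $\Psi E\Gamma$ is smoothing, that is, $(x,-\xi)\notin\mathrm{WF}(\Psi E)$. Propagation of singularities gives the first claim. If $\Psi w_F=0$, the same argument also applies to $\xi\in\mathcal N^-$. ∎

## 3. Unique continuation

In this section $m$ may be any smooth $K$-invariant function. We use two known theorems about $H^1_{\rm loc}$ solutions of $P\varphi=0$. Suppose that $h(p)=0$, that $dh(p)$ is non-characteristic, and that $\varphi=0$ on $\{h<0\}$ near $p$. Then $\varphi=0$ near $p$ in each of the following cases.

* **(UC1)** $K(p)$ is timelike (Tataru [T]; Robbiano–Zuily [RZ]).
* **(UC2)** $(h\circ\gamma)''<0$ at $p$ for every null geodesic $\gamma$ tangent to $\{h=0\}$ at $p$ (Hörmander [Hö, Thm. 28.3.4]).

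The next lemma is a variant of results of Ionescu–Klainerman [IK] and Lerner [L].

**Lemma 3.1.** *Suppose that $h_1(p)=h_2(p)=0$ and that $\ker dh_1\cap\ker dh_2$ is spacelike of codimension two at $p$. A distributional solution supported in $\{h_1\ge0,\ h_2\ge0\}$ near $p$ vanishes near $p$.*

*Proof.* No null geodesic through $p$ stays in this set on both sides of $p$. By propagation of singularities, the solution is smooth near $p$. Rescale $h_1$ so that $dh_1+dh_2$ is non-characteristic. The function $h=h_1+h_2-C(h_1^2+h_2^2)$ is nonnegative on the support near $p$. It satisfies (UC2) for large $C$, because $dh_1^2+dh_2^2$ is positive on null vectors. ∎

We need two kinds of diamonds.

A *horizon diamond* is a set $D=\{c_-<U<0<V<c_+\}$ whose closure lies in a box. In this case put $s_-=U$ and $s_+=V$.

Next let $K(x_0)$ be future timelike. For $x$ near the orbit $t\mapsto\Phi_tx_0$, let $s_\pm(x)$ be the values of $t$ at which the future and past light cones of $x$ meet the orbit. Put $r=s_+-s_-$. Convex normal neighbourhoods provide an $r_0>0$, locally uniform in $x_0$, such that $s_\pm$ are smooth solutions of the eikonal equation on $\{0<r<r_0\}$.

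On this punctured tube $(s_-,s_+,\omega)$ are coordinates. Here $\omega\in S^{n-2}$ labels the generators of the cones $s_+=\text{const}$ by their direction at the vertex, transported to $x_0$ by the flow. A *tube diamond* is a set $D=\{s_->c_-,\ s_+<c_+\}$ with $0<c_+-c_-<r_0$.

In both cases the *edge* of $D$ is $S=\{s_-=c_-,\ s_+=c_+\}$. A *base* of $D$ is a compact acausal spacelike hypersurface, with boundary $S\cup B$ or $S$ respectively, whose interior is a Cauchy surface of $D$. For a horizon diamond, take $U/c_-=V/c_+$. A tube diamond has a base if $r_0$ is small, since after rescaling it is a small perturbation of a Minkowski diamond. By [BS], a base extends to a smooth spacelike Cauchy surface of $M$.

**Lemma 3.2.** *A solution $\varphi$ that lies in $H^1_{\rm loc}(D)$ vanishes on $D$ in each of the following cases.*

*(a) $D$ is a tube diamond and $\varphi=0$ on $D\cap\{r<\varepsilon\}$.*

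*(b) $D$ is a horizon diamond, $\varphi$ is a solution in the box, and $\varphi=0$ on $\{U>c_-,\ V<c_+\}\setminus\overline{M^+}$.*

*Proof.* Otherwise $h=(s_--c_-)(c_+-s_+)$ attains a positive maximum on $\operatorname{supp}\varphi\cap\{s_->c_-,\ s_+<c_+\}$. Its level sets are timelike. So (UC1) excludes a maximum point in $D$. In case (b), Lemma 3.1 excludes a maximum point on a horizon: take $h_1=-U$ or $h_1=V$, and $h_2=\max h-h$. ∎

**Corollary 3.3.** *A distributional solution on $M$ that is smooth in all boxes and vanishes on $\mathcal H_1\cup\mathcal H_2$ vanishes on $O^+\cup O^-$.*

*Proof.* After convolving along the flow, we may assume that $\varphi$ is smooth wherever $K$ is timelike. The horizons are characteristic, so $1_{M^+}\varphi$ is a solution in each box. By Lemma 3.2(b) it vanishes there. By Lemma 3.2(a), the set of orbits in $O^+$ around which $\varphi$ vanishes on a tube is open and closed. ∎

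## 4. The structure of an invariant Hadamard state

Let $\Lambda$ be an invariant Hadamard two-point function. Define a self-adjoint operator $L$ by $e^{itL}\psi w=\psi(w\circ\Phi_{-t})$, and put $\Delta=e^{-\beta L}$. For smooth $w$ we have $L\psi w=\psi Hw$, and hence
$$\mathcal E(w)=\langle\psi w,L\psi w\rangle+\langle\psi\bar w,L\psi\bar w\rangle.\tag{4.1}$$

The following formula is due to Kay and Wald. We give a proof valid in all dimensions.

**Proposition 4.1.** *On each horizon, $\|\psi w_F\|=\|F\|_+$.*

*Proof.* First take $F=e^{i\lambda V}A$ with $\lambda\to+\infty$. Extend it by geometric optics with phase $V$, and multiply by a cutoff in $U$ that equals $1$ near $U=0$. Up to $O_{L^2}(\lambda^{-k})$, the source $1_{U>0}P\tilde F$ is $e^{i\lambda V}$ times a smooth amplitude of polynomial size. Since $dV\in\mathcal N^+$, we get $\psi w_F=O(\lambda^{-\infty})$, uniformly for $A$ in bounded sets.

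For general $F$, write $F^\lambda(V,\omega)=F(\lambda V,\omega)$. Invariance gives $\|\psi w_F\|=\|\psi w_{F^\lambda}\|$. Let $\chi(V)$ be a real cutoff equal to $1$ near $0$. For large $\lambda$ we have $F^\lambda=\chi F_+^\lambda+\chi F_-^\lambda$, where
$$\chi F_-^\lambda=\frac1{2\pi\lambda}\int_{p<0}\chi\, e^{-ipV}\hat F(p/\lambda)\,dp.$$
By the first step, the vector associated with $\chi F_-^\lambda$ is $O(1/\lambda)$. The same holds for $\chi\overline{F_+^\lambda}$. Now (2.2) gives
$$\|\psi w_F\|^2=\lim_{\lambda\to\infty} q(\chi F^\lambda_+,\chi F_+^\lambda)=q(F_+,F_+).\qquad∎$$

Let $\mathfrak h_0$ be the closed span of the vectors $\psi w_F$ from both horizons. Write $\psi=\psi_0+\psi_1$ according to $\mathfrak h=\mathfrak h_0\oplus\mathfrak h_0^\perp$. The flow acts on each horizon by dilations. So $\mathfrak h_0$ reduces $L$ and is orthogonal to $\ker L$.

Let $X_0$ be the real span of the $\psi w_F$ with $F$ real and supported in $\mathcal H_1^+$ or $\mathcal H_2^+$. Define $Y_0$ in the same way from $\mathcal H_1^-$ and $\mathcal H_2^-$. Let $X,Y$ be their closures. The transforms $\hat F|_{p>0}$ of real $F$ are dense in $L^2(p\,dp\,d\omega)$, and a point has zero $H^{1/2}(\mathbb R)$-capacity. Therefore
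$$X+Y\text{ is dense in }\mathfrak h_0,\qquad \operatorname{Im}\langle X,Y\rangle=0,\tag{4.2}$$
where the second statement follows from $\sigma(\mathcal S^+,\mathcal S^-)=0$.

**Proposition 4.2.** *There is an antiunitary involution $\Theta$ of $\mathfrak h_0$, commuting with $e^{itL}$, such that $\Theta\psi w_F=-\psi w_{F\circ\rho}$ for real $F$. For real $w\in\mathcal S^+$ we have $\psi_0w\in X$, and for real $w\in\mathcal S^-$ we have $\psi_0w\in Y$. Moreover*
$$\Delta^{1/2}\psi_0w=\Theta\psi_0\bar w,\qquad w\in\mathcal S^+.\tag{4.3}$$

*Proof.* Let $\operatorname{supp}F\subset\mathcal H_1^+$. The vector $e^{itL}\psi w_F$ is represented by $e^{\kappa t}\hat F(e^{\kappa t}p)$, $p>0$. This extends boundedly and holomorphically to $0\le\operatorname{Im}t\le\beta/2$. So
$$\Delta^{1/2}\psi w_F=-\psi w_{F\circ\rho}.$$
The same holds on $\mathcal H_2^+$. Thus $\Delta^{1/2}X_0=Y_0$.

For $x,x'\in X_0$, the function $\langle x,e^{itL}x'\rangle$ is holomorphic in $0<\operatorname{Im}t<\beta$ and continuous up to the boundary. By (4.2) it is real on $\operatorname{Im}t=\beta/2$. Schwarz reflection gives
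$$\langle\Delta^{1/2}x,\Delta^{1/2}x'\rangle=\langle x',x\rangle.\tag{4.4}$$
This includes the case where $x$ and $x'$ come from different horizons.

The closure of $X_0+iX_0$ reduces $L$, so it contains $Y_0$ and equals $\mathfrak h_0$. The same is true of $Y_0+iY_0$. By (4.4), $\Theta(x+ix')=\Delta^{1/2}(x-ix')$ extends to an antiunitary operator commuting with $e^{itL}$. Hence $\Theta\Delta^{1/2}=\Delta^{-1/2}\Theta$, which gives $\Theta^2=1$.

The rest is standard modular theory. Suppose that $\xi\in\mathfrak h_0$ and $\operatorname{Im}\langle\xi,Y\rangle=0$. For $x\in X_0$,
$$\langle\xi,\Delta^{1/2}x\rangle=\langle\Theta x,\xi\rangle=\langle\Theta\xi,x\rangle.$$
The space $X_0+iX_0$ is dense and flow-invariant, so it is a core for $\Delta^{1/2}$. Thus $\Delta^{1/2}\xi=\Theta\xi$. If $x_j+ix_j'\to\xi$ in the graph norm, applying $\Theta\Delta^{1/2}$ gives $x_j-ix'_j\to\xi$. So $\xi\in X$.

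Apply this to $\xi=\psi_0w$ for real $w\in\mathcal S^+$, and to $\xi=\Theta\psi_0w$ for real $w\in\mathcal S^-$. ∎

For $\xi\in\mathfrak h$, define a real distributional solution by $\varphi_\xi(u)=2\operatorname{Im}\langle\psi Eu,\xi\rangle$ for real $u$. Then $\varphi_{\psi w}=w$ for real $w$.

**Proposition 4.3.** *For small $\delta$, $\psi_1E$ is smooth in all boxes. It is annihilated by $K$ on $O^\pm$. For real $w\in\mathcal S^+$, $\varphi_{\psi_1w}$ vanishes on $O^+\cup M^-$.*

*Proof.* Smoothness follows from Lemma 2.2 and invariance. Since $\psi_1w_F=0$, Green's formula shows that $\psi_1E$ is constant along the horizon generators. So its $K$-derivative vanishes on both horizons, and Corollary 3.3 applies.

By (4.2) and Proposition 4.2, $\varphi_{\psi_1w}=w-\varphi_{\psi_0w}$ vanishes on $M^-$. It therefore vanishes on $B$, and so on both horizons. Apply Corollary 3.3 again. ∎

Let $\mu_w$ be the spectral measure of $L$ in the vector $\psi_0w$. For $w,w'\in EC_c^\infty(O^+)$, formulas (2.2), (4.1), (4.3) and Proposition 4.3 give
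$$q(w,w')=\langle\psi_0w,(1-\Delta)\psi_0w'\rangle,\quad \mathcal E(w)=\int k(1-e^{-\beta k})\,d\mu_w,\quad \int e^{-\beta k}d\mu_w\le\|\psi\bar w\|^2.\tag{4.5}$$
The first identity is meant in the sense of forms.

Let $\Pi$ be the orthogonal projection onto $(\mathfrak h_0\oplus\ker L)^\perp$. It commutes with $L$, and $\Pi\psi$ vanishes on $EC_c^\infty(O^+)$. For every smooth $w\in\mathcal S^+$, (4.3) shows that the contribution of $\psi_0$ to (4.1) is nonnegative. Hence
$$\mathcal E(w)\ge-\|\Pi\psi w\|\,\|L\psi w\|-\|\Pi\psi\bar w\|\,\|L\psi\bar w\|.\tag{4.6}$$

## 5. The Killing field is timelike

**Proposition 5.1.** *If an invariant Hadamard two-point function exists, then $O^\pm=M^\pm$.*

*Proof.* The zero set $Z$ of $K$ has codimension at least two, so $M^+\setminus Z$ is connected. In normal coordinates at a zero, $K$ is linear, so it cannot be future timelike off $Z$ near that zero. It therefore suffices to show that $O^+=M^+\setminus Z$.

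Suppose not. Then some coordinate ball in $O^+$ touches $\partial O^+$ at a point $p\in M^+\setminus Z$. The vector $K(p)$ is future null. It is tangent to the ball, because $O^+$ is invariant.

Take a spacelike Cauchy surface $\Sigma'$ through $p$, and put $x=g(K,K)=|b|^2-N^2$. Near $p$ we have $N>0$ and
$$Q(\xi)=|\xi_\perp|^2-xN^{-2}|\xi_\parallel|^2,\tag{5.1}$$
where the components are taken relative to $b$.

For $f\in C_c^\infty(\Sigma')$ supported near $p$, let $w[f]\in\mathcal S^+$ have data $(f,-N^{-1}b\cdot\nabla f)$. Thus $Kw[f]=0$ on $\Sigma'$. Define a symmetric differential operator $\mathcal A$ by
$$\langle f,\mathcal Af\rangle=\int N\big(Q(df)+m|f|^2\big)=\mathcal E(w[f]).$$
Since $\mathcal E=q(H\cdot,\cdot)$, the data of $Hw[f]$ are $(0,-i\mathcal Af)$. Choose a real function $\theta$ on $\Sigma'$ with $\nabla\theta(p)=b/|b|$.

If $dx(p)\ne0$, then $O^+=\{x<0\}$ near $p$. Since $Kx=0$, we can then use coordinates $(x,y)$ on $\Sigma'$ centred at $p$. After moving $p$ within $\{x=0\}$ if necessary, one of three cases occurs.

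**Case 1: $dx(p)=0$.** The touching ball is transverse to $\Sigma'$. So $O^+\cap\Sigma'$ contains balls of radius comparable to $\lambda^{-1/2}$ at distance $O(\lambda^{-1/2})$ from $p$. Let $f$ be $e^{i\lambda\theta}$ times a bump function rescaled to such a ball, normalized by $2\lambda\|f\|^2=1$. Put $w=w[f]$.

By (5.1), $Q(d\theta)=O(\lambda^{-1})$ on the support, so $\mathcal E(w)\le C$. Directly, $q(w,w)\to1$. By (2.3), $\psi\bar w\to0$. But for every $k_0>0$, (4.5) gives
$$q(w,w)\le\mu_w((0,k_0])+\mathcal E(w)/k_0\le e^{\beta k_0}\|\psi\bar w\|^2+C/k_0.$$
For $k_0=2C$ this is a contradiction.

**Case 2: $Q(dx)>0$ at $p$.** For $G\in C_c^\infty(\mathbb R)$, put
$$f_G=c_\lambda e^{i\lambda\theta}G(\lambda^{2/3}x)\,\chi(\lambda^{1/2}y),$$
where $\chi$ is a fixed bump function and $c_\lambda$ is chosen so that $2\lambda\|f_G\|^2\to\|G\|_{L^2}^2$.

On the support, (5.1) gives $Q(d\theta)=-xN(p)^{-2}+O(\lambda^{-1})$. For the associated bilinear form it gives $Q(d\theta,\cdot)=O(\lambda^{-1/2})$. Therefore
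$$\mathcal Af_G=2\lambda^{4/3}\big(f_{hG}+\lambda^{-1/6}e_\lambda\big),\qquad h=-c_1\frac{d^2}{ds^2}-c_2s.$$
Here $c_1=NQ(dx)/2$ and $c_2=1/(2N)$ are evaluated at $p$. The error $e_\lambda$ is $c_\lambda e^{i\lambda\theta}$ times an amplitude that is bounded in $C_c^\infty$ in the rescaled variables.

All these functions concentrate at frequency $\lambda\,d\theta(p)+o(\lambda)$. Put $I_\lambda G=\psi w[f_G]$. Then (2.3) yields
$$\langle I_\lambda G,I_\lambda G'\rangle\to\langle G,G'\rangle,\qquad \lambda^{-1/3}LI_\lambda G-I_\lambda hG\to0.$$
It also yields $\psi\overline{w[f_G]}\to0$ and $\|L\psi\overline{w[f_G]}\|=O(\lambda^{1/3})$.

Along a subsequence, $\langle I_\lambda G,\Pi I_\lambda G'\rangle\to\langle G,\Pi_\infty G'\rangle$ for a bounded operator $\Pi_\infty$ on $L^2(\mathbb R)$. Since $\Pi$ commutes with $L$ and $h$ is essentially self-adjoint on $C_c^\infty$, $\Pi_\infty$ commutes with $h$. It also annihilates $C_c^\infty(-\infty,0)$.

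The operator $h$ has simple spectrum, so $\Pi_\infty$ is a function of $h$. The generalized eigenfunctions of $h$ are Airy functions, which vanish on no interval. Hence $\Pi_\infty=0$.

Multiplying (4.6) by $\lambda^{-1/3}$ and passing to the limit gives $\langle G,hG\rangle\ge0$ for all $G$. This is false.

**Case 3: $dx(p)\neq0$, and $Q(dx)=0$ on $\{x=0\}$ near $p$.** By (5.1), $\nabla x$ is parallel to $b$ on $\{x=0\}$. Thus $Q(dx)=-c(y)x+O(x^2)$ with $c>0$, and $Q(dx,\cdot)=O(x)$. Put $f_G=G(\lambda x)\chi(y)$. Then
$$\mathcal E(w[f_G])\to-c_3\int s\,|G'(s)|^2\,ds,\qquad c_3>0.\tag{5.2}$$

The function $\mathcal Af_G$ is a sum of fixed test functions multiplied by $G(\lambda x)$, $\lambda G'(\lambda x)$ and $\lambda(sG'')(\lambda x)$. Since $sG''=(sG'-G)'$, these terms are bounded in $H^{-1/2}$. So $\|L\psi w[f_G]\|=O(1)$ by (2.3).

Also by (2.3), $\|\psi w[f]\|^2$ is, up to $O(\|f\|^2)$, a quadratic form with principal symbol $(|\xi|+b\cdot\xi/N)^2/2|\xi|$. On the two conormal directions of $\{x=0\}$, this symbol equals $2|\xi|$ and $0$. Hence, for one of the half-lines $I=\mathbb R_\pm$,
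$$\|\psi w[f_G]\|^2\to c_4\int_I|k|\,|\hat G(k)|^2\,dk.$$

The transforms of functions in $C_c^\infty(-\infty,0)$ are dense in $L^2(I,|k|dk)$. Indeed, a tempered distribution with one-sided spectrum that vanishes on a half-line is zero. For these $G$ we have $\Pi\psi w[f_G]=0$. So $\Pi\psi w[f_G]\to0$ for every $G$.

Taking a real $G\neq0$ supported in $(0,\infty)$, we see that (5.2) contradicts (4.6). ∎

**Corollary 5.2.** *If an invariant Hadamard two-point function exists, the wedges are non-parabolic.*

*Proof.* We use Bogoliubov's inequality. For $v,w\in\mathcal S_c^+$, (4.5) and the Cauchy–Schwarz inequality give
$$|q(v,w)|^2\le\mathcal E(v)\int\frac{1-e^{-\beta k}}k\,d\mu_w\le\beta\,\mathcal E(v)\big(\|\psi w\|^2+\|\psi\bar w\|^2\big).$$
On $\Sigma^+$, take $v=w[f]$, and let $w$ have data $(0,\chi)$ with $\int\chi=1$. Then $|\int\chi f|^2\le C\mathcal E(w[f])$. The Poincaré inequality gives (1.1). ∎

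## 6. The energy space

This section assumes only conditions 1 and 3 of Theorem A.

Let $\mathfrak E^+$ be the completion of $\mathcal S_c^+$ for the energy. By (1.1), (2.1) and the Poincaré inequality, it is a space of solutions on $M^+$ with data in $H^1_{\rm loc}\times L^2_{\rm loc}$. The flow acts on it as a unitary group $e^{itH}$, and $\mathcal S_c^+$ is a core for $H$. Let $q^+$ denote the integral defining $q$, taken over $\Sigma^+$ only.

**Lemma 6.1.** *The operator $H$ is injective. Let $w$ be a solution on $M^+$ with data $(f_0,f_1)\in H^1(\Sigma^+)\times L^2(\Sigma^+)$, supported in a fixed compact subset of $\Sigma^+\cup B$. Then $w\in\mathfrak E^+$. If also $f_0|_B=0$, then $w\in\operatorname{Ran}H$ and*
$$q^+(v,w)=\mathcal E(v,H^{-1}w),\qquad v\in\mathfrak E^+.$$
*The vectors $w$ and $H^{-1}w$ depend continuously on the data.*

*Proof.* Let $s$ be the distance to $B$ in $\Sigma$. Near $B$ we have $N\asymp s$ and $b=O(s^2)$. The energy density is therefore comparable to $s(|f_1|^2+|\nabla f_0|^2+m|f_0|^2)$. For smooth data, logarithmic cutoffs in $s$ show that $w\in\mathfrak E^+$. The general case follows by density.

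Suppose that $f_0|_B=0$. Hardy's inequality bounds $\|N^{-1/2}f_0\|$ by $C\|f_0\|_{H^1}$. We also have
$$\int_0^\varepsilon|v|^2ds\le C\int_0^\varepsilon s^2|\partial_sv|^2ds+C\int_{\varepsilon/2}^\varepsilon|v|^2ds.$$
So $\mathcal E(v)$ controls the $L^2$ norm of $v$ on compact subsets of $\Sigma^+\cup B$. Hence $q^+(\cdot,w)$ is bounded on $\mathfrak E^+$, and equals $\mathcal E(\cdot,\hat w)$ for some $\hat w$.

For $v\in\mathcal S_c^+$ we have $\mathcal E(Hv,\hat w)=q^+(Hv,w)=\mathcal E(v,w)$. Thus $H\hat w=w$. In particular $H$ has dense range, so it is injective. ∎

## 7. Construction of the wedge reflection

We return to an invariant Hadamard two-point function. By Section 5, conditions 1 and 3 hold. We show that $\Theta$ is induced by an isometry. The functions $s_\pm$, the diamonds and the energy in $M^-$ are defined using the reversed time orientation.

### 7.1 Transferring solutions between the wedges

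For real $w\in\mathcal S^\pm$, put
$$Tw=-\varphi_{\Theta\psi_0w}\big|_{M^\mp},$$
and extend $T$ complex-linearly. Call real $z\in\mathcal S^+$ and $z'\in\mathcal S^-$ *matched* if $\Theta\psi_0z=-\psi_0z'$. By Proposition 4.3, this implies $Tz=z'$ and $Tz'=z$ on the respective wedges. For real $F$ supported in $\mathcal H_j^+$, the solutions $w_F$ and $w_{F\circ\rho}$ are matched.

Since $\langle\xi,\Theta\eta\rangle=\langle\eta,\Theta\xi\rangle$, we have
$$\sigma(w',Tw)=\sigma(w,Tw')\qquad\text{for real }w\in\mathcal S_c^+,\ w'\in\mathcal S_c^-.\tag{7.1}$$

**Lemma 7.1.** *$T$ maps $\mathcal S^\pm$ continuously into $\mathfrak E^\mp$. If $w\in\mathcal S_c^\pm$, then $Tw$ is smooth.*

*Proof.* For real $w\in\mathcal S_c^+$, (4.3) gives $d\mu_w(-k)=e^{-\beta k}d\mu_w(k)$. So the energy of $w$ equals
$$2\langle\psi_0w,L\tanh(\beta L/2)\psi_0w\rangle.$$
The same formula holds in $M^-$, and this quadratic form is invariant under $\Theta$.

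The vectors $\psi_0w'$ with real $w'\in\mathcal S_c^-$ are dense in $Y$. After convolution along the flow, they approximate $-\Theta\psi_0w\in Y$ in the graph norm of $L$. The approximants $w'$ are Cauchy in $\mathfrak E^-$ and converge to $Tw$ as distributions. So $T$ preserves energy, and the first claim follows by density.

Finally, $K^jTw=TK^jw\in H^1_{\rm loc}$ for all $j$. Since $K$ is timelike and $PTw=0$, the solution $Tw$ is smooth. ∎

A *local reflection* is an isometric embedding $R$ of an invariant open set $O\subset M^+$ into $M^-$, commuting with the flow, such that $(Tw)\circ R=w$ on $O$ for all $w\in\mathcal S_c^+$.

**Lemma 7.2.** *The last condition holds if and only if $Eu$ and $-E(u\circ R^{-1})$ are matched for all real $u\in C_c^\infty(O)$. The union of all local reflections is a local reflection.*

*Proof.* Put $\zeta=\psi_0Eu-\Theta\psi_0E(u\circ R^{-1})\in X$. For real $w\in\mathcal S_c^+$,
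$$2\operatorname{Im}\langle\zeta,\psi_0w\rangle=\int u\,\big(w-(Tw)\circ R\big).$$
By (4.2), the left side vanishes for all $w$ exactly when $\zeta=0$. This proves the first claim. That criterion is symmetric in the two wedges, so also $w'\circ R=Tw'$ on $O$ for $w'\in\mathcal S_c^-$.

The union is therefore single-valued and injective, provided that $\mathcal S_c^\pm$ separates the points of $M^\pm$. If it did not, we would have $E\delta_x=E\delta_y$ with $x\neq y$. Comparing wavefront sets, every null geodesic through $x$ would pass through $y$. One of the sets $\partial J^\pm(x)$ in the wedge would then be compact. By Penrose's argument this is impossible, because the wedge has a connected noncompact Cauchy surface. ∎

**Lemma 7.3.** *Let $D$ be a horizon diamond and let $\xi\in X$ with $\varphi_\xi\in H^1_{\rm loc}(M^+)$. Suppose that $\operatorname{Im}\langle\psi w_F,\xi\rangle=0$ for all real $F$ supported in $\mathcal H_1^+\cap\{V<c_+\}$ or in $\mathcal H_2^+\cap\{U>c_-\}$. Then $\varphi_\xi=0$ on $D$.*

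*Proof.* By (4.2) and the capacity statement preceding it, the hypothesis extends to all real $F$ supported in $\mathcal H_1\cap\{V<c_+\}$. Also $\varphi_\xi=0$ on $M^-$.

Let $u$ be real and supported in the part $\{U>0,\ V<c_+\}$ of the box. Put $z=E_{\rm adv}u$. Choose a cutoff $\chi$ in the box that equals $1$ near $\operatorname{supp}u$ and near $\operatorname{supp}z\cap\{U,V\ge0\}$. As in (2.7),
$$Eu=w_F-E(1_{U>0}[P,\chi]z),\qquad F=\chi z|_{\mathcal H_1}.$$
Here $F$ is supported in $\{V<c_+\}$, and the last source is an $L^2$ function supported in $\overline{M^-}$. So $\varphi_\xi(u)=0$.

In the same way, using $\mathcal H_2$ and $E_{\rm ret}$, we get $\varphi_\xi=0$ on $\{V<0,\ U>c_-\}$. Apply Lemma 3.2(b). ∎

### 7.2 The local inverse problem

**Proposition 7.4.** *In each of the following cases, $R$ is a local reflection on $\Omega$.*

*(H) $\Omega$ is the union of all horizon diamonds, and $R=\rho$.*

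*(T) A local reflection $R_0$ is defined near $x_0$, the radius $r_0$ of Section 3 is valid at both $x_0$ and $R_0x_0$, and $\Omega=\{r<r_0\}$. The map $R$ identifies the coordinates $(s_-,s_+,\omega)$ of the two tubes, with directions identified by $dR_0$.*

*Proof.* In both cases $R$ is a diffeomorphism onto its image that commutes with the flow and maps diamonds to diamonds. In case (T), $R=R_0$ on a thin tube $\{r<\varepsilon\}$. Fix a diamond $D\subset\Omega$ of the corresponding kind, with edge $S$.

*Step 1. If $w\in\mathcal S^+$ vanishes on $D$, then $Tw$ vanishes on $RD$. The same holds with the wedges exchanged.*

We may take $w$ real. For a matched pair $(z,z')$,
$$2\operatorname{Im}\langle\psi_0z',\Theta\psi_0w\rangle=\sigma(z,w).$$
In case (H), take $z=w_F$ with $F$ as in Lemma 7.3. Then $\sigma(z,w)=0$ by (2.5), and Lemma 7.3 applies in $M^-$. In case (T), take $z=Eu$ with $u$ supported in $D\cap\{r<\varepsilon\}$. Lemma 7.2 shows that $Tw=0$ on $RD\cap\{r<\varepsilon\}$, and Lemma 3.2(a) applies.

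*Step 2. For $w\in\mathcal S^+$, the trace of $Tw$ on $RS$ depends only on the trace of $w$ on $S$.*

These traces are defined through the Cauchy data and lie in $H^{1/2}$. Suppose that $w$ is real and $w|_S=0$. Let $w_{\rm in}$ have the data of $w$ on a base of $D$, and zero data on the rest of a Cauchy surface extending that base. Its data lie in $H_0^1\times L^2$ of the base. So $w_{\rm in}=\lim Eu_j$ in $\mathcal S$, with $u_j\in C_c^\infty(D)$.

The difference $w-w_{\rm in}$ vanishes on $D$. By Step 1, $T(w-w_{\rm in})$ has zero trace on $RS$.

Let $w'\in\mathcal S_c^-$ be real, with data supported outside a base of $RD$. By Step 1, $Tw'=0$ on $D$. Then (7.1) gives
$$\sigma(w',Tw_{\rm in})=\lim\sigma(Eu_j,Tw')=0.$$
So the data of $Tw_{\rm in}$ vanish outside that base, and its trace on $RS$ is zero too.

Using a bounded extension operator and Lemma 7.1, we obtain a bounded operator $T_S$ on $H^{1/2}(S)$ such that
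$$((Tw)\circ R)|_S=T_S(w|_S).$$

*Step 3. $T_S$ is multiplication by a smooth positive function $c$ on $\Omega$ that does not depend on $D$.*

Let $\alpha$ and $\alpha'$ be positive flow-invariant solutions of (2.4), with phase $s_+$, on $\Omega$ and $R\Omega$. In case (H), normalize both to be $1$ on $\mathcal H_1$. In case (T) they are defined off the central orbits, and we require $\alpha'\circ R=\alpha$ for $r<\varepsilon$. Put $c=(\alpha'\circ R)/\alpha$.

Let $W_\lambda$ be a geometric optics solution of high order, with phase $s_+$ and leading amplitude $\alpha A(s_+,\omega)$. Here $A$ is any smooth function supported close to $s_+=c_+$.

In case (H), let $w_\lambda=w_F$ with $F=W_\lambda|_{\mathcal H_1}$. Apply (2.6) with $\tilde F=\chi(U)W_\lambda$, where $\chi=1$ near $[c_-,0]$. The energy estimate shows that $w_\lambda-W_\lambda\to0$ in the local energy norm near $S$.

In case (T), decrease $\varepsilon$ so that $2\varepsilon<c_+-c_-$. Let $\chi(r)$ vanish near $r=0$ and equal $1$ for $r\ge\varepsilon/2$. Put $u=[P,\chi]W_\lambda$ and $w_\lambda=Eu$. Near $S$ we have $E_{\rm ret}u=0$ and $E_{\rm adv}u-W_\lambda\to0$ in the same norm.

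In the two cases, $Tw_\lambda$ equals $w_{F\circ\rho}$ or $-E(u\circ R^{-1})$. This is the same construction carried out in the time-reversed $M^-$. Hence, in $H^{1/2}(S)$,
$$e^{-i\lambda c_+}w_\lambda|_S\to\alpha A,\qquad e^{-i\lambda c_+}((Tw_\lambda)\circ R)|_S\to c\,\alpha A.$$
So $T_S=c$. The edges cover $\Omega$, apart from the central orbit in case (T), near which $c=1$. We conclude that
$$(Tw)\circ R=c\,w\quad\text{on }\Omega,\qquad w\in\mathcal S_c^+.\tag{7.2}$$

*Step 4. $c=1$ and $R$ is an isometry.*

Put $g'=R^*g$. By (7.2), $P_{g'}(cw)=0$ for all $w\in\mathcal S_c^+$. At any point, these $w$ realize every 2-jet allowed by $P_gw=0$. So the operator $P_{g'}\circ c$ is a pointwise multiple of $P_g$.

Comparing second-order terms gives $g'=e^{2\phi}g$. Comparing first-order terms shows that $c\,e^{(n-2)\phi/2}$ is constant. The constant is $1$. In case (T) this is seen on the thin tube. In case (H), $c$ and $g'$ extend smoothly to the boxes, with $c=1$ and $g'=g$ at $B$.

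Applying the operator identity to $\gamma=1/c$ now gives
$$-\Box_g\gamma+m\gamma=m\,\gamma^{(n+2)/(n-2)}.$$
So $\gamma-1$ solves a linear Klein–Gordon equation on $\Omega$ with a smooth flow-invariant potential.

In case (T), $\gamma-1$ vanishes on the thin tube. In case (H), it is invariant and vanishes on $B$, so it vanishes on both horizons. Its extension by zero from the wedge is then a solution in each box. In either case Lemma 3.2 gives $\gamma=1$. ∎

### 7.3 Globalization

Let $R:O\to M^-$ be the union of all local reflections. By case (H), $O$ is nonempty and $R=\rho$ near $B$.

Suppose that $O\ne M^+$. Take a smooth path $\eta:[0,1]\to M^+$ with $\eta([0,1))\subset O$ and $\eta(1)\notin O$. For large $C$, the curves
$$\eta_\pm(s)=\Phi_{\pm C(s-1)}\eta(s)$$
are future and past timelike respectively. For $s<1$, the point $x_s=\eta_+(s)$ lies on a causal curve in $O$ from $\eta_+(0)$ to $\eta_-(0)$: follow $\eta_+$, then an orbit, then $\eta_-$ backwards. By global hyperbolicity of $M^-$, the points $Rx_s$ stay in a compact subset of $M^-$.

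One radius $r_0$ is therefore valid at all the points $x_s$ and $Rx_s$. For $s$ near $1$, the tube of radius $r_0$ about the orbit of $x_s$ contains $\eta(1)$. Case (T) gives $\eta(1)\in O$, a contradiction.

Thus $O=M^+$. By symmetry $R$ is onto $M^-$, so it is a wedge reflection. This completes the proof of necessity in Theorem A.

## 8. Existence

Assume conditions 1–3. Extend $R$ by $R^{-1}$ on $M^-$ and by $\rho$ near $B$. By [S, Prop. 2.7] we may choose $\Sigma$ with $R\Sigma=\Sigma$. Condition (1.1) is unaffected, since it depends only on the orbit space.

For $w\in\mathcal S$, put
$$w_e=\tfrac12(w+w\circ R)|_{M^+},\qquad w_o=\tfrac12(w-w\circ R)|_{M^+}.$$
The odd part has zero trace on $B$. By Lemma 6.1 we can therefore define a continuous map $\psi:\mathcal S\to\mathfrak E^+$ by
$$\psi w=a(H)\,w_e+a(H)^{-1}H^{-1}w_o,\qquad a(k)=\Big(\frac{\tanh(\beta k/4)}k\Big)^{1/2}.\tag{8.1}$$
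Here we use that $a$ is bounded, that $a^{-1}=O(\langle k\rangle^{1/2})$, and that $H^{-1}w_o\in\operatorname{Dom}H$.

**Commutation relations.** The function $a$ is even, and $H$ anticommutes with complex conjugation. So $\psi\bar w$ is the conjugate of $a(H)w_e-a(H)^{-1}H^{-1}w_o$. The left side of (2.2) therefore equals
$$2\mathcal E(w_e,H^{-1}w'_o)+2\mathcal E(H^{-1}w_o,w'_e)=2q^+(w_e,w_o')+2q^+(w_o,w_e')=q(w,w').$$
The last step uses that $R$ reverses time. Thus $\psi$ defines a two-point function $\Lambda_{\rm HHI}$. It is invariant, with $L=H$, and so it has no zero modes.

**The wedges.** For $w\in\mathcal S_c^+$, formula (8.1) gives
$$\|\psi w\|^2=\mathcal E\big(w,[H(1-e^{-\beta H})]^{-1}w\big),\qquad e^{-\beta H/2}\psi w=-\psi(w\circ R).$$
The first formula, read in the sense of forms, is the $\beta$-KMS covariance. The second shows that on $M^+$ the distribution $\psi E$ is a boundary value of one that is holomorphic in Killing time for $0<\operatorname{Im}t<\beta/2$.

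Hence $\xi(K)\ge0$ on its wavefront set, as in [SV, SVW]. Since $K$ is future timelike, $\mathrm{WF}(\psi E)\subset\mathcal N^+$ over $M^+$. Over $M^-$ both the strip and the direction of $K$ are reversed, and the conclusion is the same.

**The horizons.** We prove that $\|\psi w_F\|=\|F\|_+$ on $\mathcal H_1$. The proof for $\mathcal H_2$ is the same, with $U=-e^{-\kappa\tau}$.

Put $V=e^{\kappa\tau}$. Let $\mathfrak K$ be the completion of $C_c^\infty(\mathcal H_1^+)$ for the squared norm $2\int|\partial_\tau F|^2d\tau\,d\omega$. On $\mathfrak K$ we have $H=i\partial_\tau$. For $F\in C_c^\infty(\mathcal H^+_1)$, Lemma 6.1 and (2.5) give
$$\mathcal E(w_F)=q(w_F,w_{HF})=\|F\|^2_{\mathfrak K}.$$
So $F\mapsto w_F$ extends to an isometry $\iota:\mathfrak K\to\mathfrak E^+$ that intertwines the functions of $H$.

For general $F\in C_c^\infty(\mathcal H_1)$ we have $w_F|_{M^+}=\iota(F|_{V>0})$. Indeed, let $\chi$ vanish on $(-\infty,-2]$ and equal $1$ on $[-1,\infty)$. Then $F_j=\chi(\tau/j)F$ converges to $F|_{V>0}$ in $\mathfrak K$. By (2.5), $w_{F_j}=w_F$ on any given compact subset of $M^+$ for large $j$.

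Formula (2.5), applied to $w=Eu$, also gives $w_F\circ R=w_{F\circ\rho}$ on $M^+$. Consequently
$$\psi w_F=\iota\,\Xi F,\qquad \Xi F=a(H)F_e+a(H)^{-1}H^{-1}F_o,$$
where $F_e$ and $F_o$ are the even and odd parts of $F$ in $V$, restricted to $V>0$.

The map $\Xi$ is also defined on $F_\pm$ and their conjugates. These functions are smooth and $O(|V|^{-1})$, with derivative $O(|V|^{-2})$, in their closed half-planes of holomorphy. For such a function $G$, integration by parts gives
$$\|\Xi G\|^2-\|\Xi\bar G\|^2=4\operatorname{Re}\langle G_e,H^{-1}G_o\rangle_{\mathfrak K}=q(G,G).$$

Suppose that $G$ is holomorphic in the upper half-plane. Shifting $\tau$ by $i\beta/2$ gives $G(-\,\cdot)=e^{\beta H/2}G$ in $\mathfrak K$. Then $G_o=-\tanh(\beta H/4)G_e$, and so $\Xi G=0$. This applies to $F_-$ and to $\overline{F_+}$. Therefore
$$\|\psi w_F\|^2=\|\Xi F_+\|^2=q(F_+,F_+)=\|F\|_+^2.$$

By Lemma 2.2, the Hadamard condition holds over $B$. It thus holds over all of $\Sigma$, and by propagation of singularities on $M$. Theorem A is proved. ∎

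## 9. Proof of Theorem B

Let $\Lambda$ be any invariant Hadamard two-point function. By Proposition 4.3, $\psi_1E$ is smooth near $B$ and stationary in the wedges. Since $K$ is timelike there, it is smooth in the wedges too. So it is a smooth solution on $M$. Its $K$-derivative has zero Cauchy data and therefore vanishes. Hence $\mathfrak h_0^\perp=\ker L$.

Next we show that $\psi_0$ is independent of $\Lambda$, up to unitary equivalence. By Proposition 4.1, each horizon generates a copy of $L^2(p\,dp\,d\omega)$ in $\mathfrak h$, in which the vectors coming from real $F$ are dense. For real $w$ and $F$,
$$2\operatorname{Im}\langle\psi w_F,\psi w\rangle=\sigma(w_F,w).$$
This determines the projection of $\psi w$ onto each of the two copies. Taking $w=w_G$, it also determines all inner products between the copies. So it determines $\mathfrak h_0$ and $\psi_0$.

For $\Lambda_{\rm HHI}$ we have $\ker L=0$, so $\psi=\psi_0$. It follows that in general $\Lambda=\Lambda_{\rm HHI}+W$, with
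$$W(\bar u,u')=\langle\psi_1Eu,\psi_1Eu'\rangle.$$
The kernel $W$ is smooth, of positive type, and stationary in each variable. It is symmetric, hence real, because the two commutators agree. It vanishes exactly when $\Lambda$ has no zero modes. Conversely, adding any such $W$ to $\Lambda_{\rm HHI}$ gives an invariant Hadamard two-point function.

By (4.2), real solutions have dense image in the one-particle space of $\Lambda_{\rm HHI}$. This is the criterion for purity of the quasi-free state [KW, App. A]. The KMS property was shown in Section 8. ∎

## 10. Proof of Theorem C

Here $r$ is the area radius. A two-point function means a distributional bisolution of positive type in the interior, with commutator $iE_D$, where $E_D$ is the Dirichlet propagator. We impose no regularity condition at the wall, which is the set $\{-UV=c,\ V>0\}$ for some $c>0$.

Suppose that an invariant two-point function is Hadamard near $B$. Choose the boxes so small that they avoid the wall and the state is Hadamard in them. Each box is globally hyperbolic, and $E_D=E$ within it. So Lemma 2.1 and Proposition 4.1 apply in each box and define the vectors $\psi w_F$.

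If $F$ is supported in $\mathcal H_j^\pm$, its source can be taken in $L^2_c(\overline{M^\pm})$. The two wedges are still causally disjoint. So $\operatorname{Im}\langle X,Y\rangle=0$, and the proof of (4.4) is unchanged. For real $F\in C_c^\infty(\mathcal H_1^+)$ and $G\in C_c^\infty(\mathcal H_2^+)$, it gives
$$\operatorname{Im}\langle\psi w_G,\psi w_F\rangle=-\operatorname{Im}\langle\psi w_{G\circ\rho},\psi w_{F\circ\rho}\rangle.$$
The right side is a commutator in the left wedge, where $E_D=E$. By the reflection symmetry of Kruskal spacetime, the left side therefore has the same value as without the wall.

Let $z_D=E_D(1_{V>0}P\tilde G)$, and let $z=E(1_{V>0}P\tilde G)$ be the solution without the wall. By (2.5), we have shown that $d=z_D-z$ satisfies $\partial_Vd=0$ on $\mathcal H_1^+$. By (2.6) and finite propagation speed, $d=0$ in the right wedge for small $V>0$. So $d=0$ on $\mathcal H_1^+$.

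Take $G$ spherically symmetric. Then $\partial_U\partial_V(rd)+\mathcal V\,rd=0$ for a smooth function $\mathcal V(U,V)$. Uniqueness for the two-dimensional Goursat problem, on the rectangles $[U,0]\times[0,V]$, gives $d=0$ up to the wall. Thus $z$ vanishes on the wall for every such $G$, and by linearity for complex $G$ as well.

But for $G=e^{i\lambda U}A(U)$, geometric optics gives
$$rz=r_H\,e^{i\lambda U}A(U)+O(1/\lambda)$$
locally uniformly in the right wedge, where $r_H$ is the horizon radius. For $A\ne0$ and large $\lambda$, this does not vanish on the wall. ∎
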